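# Aleksandrov and Krylov–Safonov estimates for Hörmander operators with measurable coefficients, and ergodicity of hypoelliptic G-diffusions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X_0,\dots,X_m$ be smooth vector fields satisfying Hörmander's condition. We prove the Aleksandrov–Bakelman–Pucci (ABP) maximum principle, interior Hölder estimates and the Harnack inequality for $\sum a_{ij}X_iX_j+\sum b_iX_i+X_0$, with bounded measurable coefficients and arbitrary ellipticity ratio. The key estimate holds for all nonnegative matrices $a$, with weight $(\det a)^{1/(m+1)}$. Its Lebesgue exponent depends only on the number of fields and the step. As an application, we prove the strong Feller property and exponential ergodicity for hypoelliptic SDEs driven by $G$-Brownian motion.

## 1. Introduction

Zhao and Zhao [ZZ] proved that a locally uniformly elliptic $G$-diffusion with a Lyapunov function converges exponentially to a unique invariant sublinear expectation. Ellipticity enters through the Krylov–Safonov theorem [KS]. For ordinary diffusions, Hörmander's bracket condition is enough for the corresponding smoothing. Under volatility uncertainty the covariance is an arbitrary adapted process, so one needs a Krylov–Safonov theory for Hörmander operators with no regularity of the coefficients. This is a long-standing problem in its own right (see the introduction of [L+]), and we solve it here.

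### 1.1. Setting

Let $X_0,\dots,X_m$ be smooth vector fields on an open set $\Omega\subset\mathbb R^n$. Give $X_0$ weight 2 and the other fields weight 1. We assume **Hörmander's condition**: for some $s\ge2$, the fields and their commutators of weight at most $s$ span $\mathbb R^n$ at every point. The drift $X_0$ may vanish. In evolution equations, time is one of the coordinates.

For a symmetric matrix $a$ and a vector $b$, write
$$L_{a,b}=\sum_{i,j=1}^m a_{ij}X_iX_j+\sum_{i=1}^m b_iX_i+X_0,\qquad L_a=L_{a,0},\qquad \gamma=\frac1{m+1},$$
and put $X\phi=(X_1\phi,\dots,X_m\phi)$.

Fix $0<\lambda\le\Lambda$. Let $\mathcal P^+\phi$ and $\mathcal P^-\phi$ be the maximum and minimum of $L_{a,b}\phi$ over $\lambda I\le a\le\Lambda I$ and $|b|\le\Lambda$. For continuous $f\ge0$, the inequality $\mathcal P^-u\le f$ is understood in the viscosity sense, with $u$ lower semicontinuous. The inequality $\mathcal P^+u\ge-f$ means $\mathcal P^-(-u)\le f$. When $f=0$ we speak of supersolutions and subsolutions.

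This covers linear equations with measurable coefficients. If $u\in C^2$ solves $L_{a(x),b(x)}u=g$ a.e., both inequalities hold with $f=(\mathcal P^-u)^++(\mathcal P^+u)^-$, and $f\le|g|$ a.e.

The **attainable set** $\mathcal R(x)$ consists of the points reached from $x$ within $\Omega$ by concatenating forward integral curves of fields $\omega_0X_0+\sum\omega_iX_i$, with constants $\omega_0\ge0$ and $\omega_i\in\mathbb R$.

### 1.2. Previous results

* For smooth coefficients, Harnack inequalities go back to Bony [Bo]; see [KP] for the formulation on attainable sets. Heat-type Hörmander operators with Hölder coefficients are treated in [BBLU].
* On Heisenberg and H-type groups, Harnack's inequality for measurable coefficients was proved under a Cordes–Landis restriction on $\Lambda/\lambda$ by Gutiérrez and Tournier [GT] and Tralli [T]. Continuous symplectic coefficients are treated in [AGT]. On H-type groups, no ABP exponent below the homogeneous dimension works for all ratios [DGN].
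* For the kinetic operator $\partial_t+v\cdot\nabla_x-a:D_v^2$, the Cordes–Landis case is in [AT]. The general case was settled in 2026: see Hao and Zhang [HZ], and the exposition [L+] of a proof found by an AI system. These proofs use Gaussian regularisations adapted to the linear drift. Their ABP exponent tends to infinity with $\Lambda/\lambda$. Exponents independent of the ratio were obtained in [LMM] for coefficients depending on only some of the variables.
* Invariant expectations for $G$-SDEs were constructed under strong dissipativity in [HLWZ], and under local ellipticity in [ZZ].

To my knowledge, the ABP and Harnack estimates for general measurable coefficients were open even on the first Heisenberg group. The note [L+] also refers to further unpublished material on ABP-type estimates, which I have not seen.

### 1.3. Results

We write $\|\nu\|$ for the total variation of a measure.

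**Theorem 1 (Aleksandrov–Krylov estimate).** There is $q_0=q_0(m,s)<\infty$ with the following property. Let $q>q_0$, let $K\subset\Omega$ be compact, and let $a$ be any Borel field of nonnegative symmetric matrices. Let $\mu,\nu$ be finite nonnegative measures on $K$ such that $(1+\operatorname{tr}a)\mu\le\nu$ and
$$\Big|\int L_a\phi\,d\mu\Big|\le\int(|\phi|+|X\phi|)\,d\nu\qquad\text{for all }\phi\in C^\infty(\Omega).$$
Then, for every Borel $f\ge0$,
$$\int f\,(\det a)^{\gamma}\,d\mu\le C\|\nu\|\,\|f\|_{L^q(K)},$$
where $C$ depends only on the fields, $K$ and $q$.

This gives a hypoelliptic form of Krylov's estimate [K]. Let $Z$ be a continuous process that stays in $K$ up to a stopping time $\tau$. Suppose that, up to $\tau$, $\phi(Z_t)-\int_0^tL_{a_r,b_r}\phi(Z_r)\,dr$ is a local martingale for every smooth $\phi$, where $a_t\ge0$ and $b_t$ are progressively measurable. Then
$$E\int_0^\tau(\det a_t)^\gamma f(Z_t)\,dt\le C\|f\|_{L^q(K)}\Big(1+E\int_0^\tau(1+\operatorname{tr}a_t+|b_t|)\,dt\Big),\tag{1.1}$$
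provided the last expectation is finite. Indeed, let $\mu$ be the occupation measure and $a(x)$ the conditional mean of $a_t$ given the position. Let $\nu$ be the sum of the laws of $Z_0$ and $Z_\tau$ and the occupation measure weighted by $1+\operatorname{tr}a_t+|b_t|$. Then apply Theorem 1 and the concavity of $\det^\gamma$.

In the next two theorems $q>q_0$, and constants do not depend on $u$ or $f$.

**Theorem 2 (ABP maximum principle).** Let $D\Subset\Omega$ be open.

(a) Suppose that $\overline D$ contains no attainable set $\mathcal R(x)$. If $u$ is upper semicontinuous on $\overline D$ and $\mathcal P^+u\ge-f$ in $D$, then
$$\sup_Du\le\sup_{\partial D}u+C\|f\|_{L^q(D)}.$$

(b) Let $\Omega$ be a Carnot group with horizontal basis $X_1,\dots,X_m$, and let $D_H^2u$ be the symmetric part of $(X_iX_ju)$. For $u\in C^2(D)\cap C(\overline D)$,
$$\sup_Du\le\sup_{\partial D}u+C\big\|\det(-D_H^2u)^{1/m}\big\|_{L^q(\{D_H^2u\le0\})}.$$

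The hypothesis in (a) is automatic when $X_0=0$, by Chow's theorem, and for evolution equations.

**Theorem 3 (Krylov–Safonov theory).**

(a) For compact $K\subset\Omega$ there are $\alpha,C>0$ such that, if $\mathcal P^-u\le f$ and $\mathcal P^+u\ge-f$ in $\Omega$, then
$$\|u\|_{C^\alpha(K)}\le C\big(\|u\|_{L^\infty(\Omega)}+\|f\|_{L^q(\Omega)}\big).$$

(b) Let $K,K'\subset\Omega$ be compact, with $K'$ in the interior of $\bigcap_{x\in K}\overline{\mathcal R(x)}$. There are $p,C>0$ such that, if $u\ge0$ and $\mathcal P^-u\le f$ in $\Omega$, then
$$\|u\|_{L^p(K')}\le C\big(\inf_Ku+\|f\|_{L^q(\Omega)}\big).$$
If also $\mathcal P^+u\ge-f$, the same bound holds for $\sup_{K'}u$.

(c) Let $X_0=0$, and let $B_X$ denote Carnot–Carathéodory balls. For compact $K\subset\Omega$ there are $C,r_1>0$ such that the following holds for $x\in K$ and $r\le r_1$. If $u\ge0$ and $\mathcal P^-u\le\partial_tu\le\mathcal P^+u$ in $(0,5r^2)\times B_X(x,2r)$, then
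$$\sup_{[r^2,2r^2]\times B_X(x,r)}u\le C\inf_{[3r^2,4r^2]\times B_X(x,r)}u.$$
In particular, time-independent solutions satisfy $\sup_{B_X(x,r)}u\le C\inf_{B_X(x,r)}u$.

The application to $G$-diffusions is Theorem 4 in Section 6. Since $q_0$ does not depend on the ellipticity ratio, Theorems 1 and 2(a) improve on [HZ, L+] even in the kinetic case. The optimal value of $q_0$ is not determined here.

### 1.4. Method

As in [FS, HZ, L+], we work with adjoint solutions. Suppose that $\mu$ concentrates on balls of small total volume. A singular integral argument shows that the averages of $a$ over these balls cannot all be close to one nondegenerate matrix. This step adapts the use of weak-type bounds and positivity by De Philippis and Rindler [DR].

Concavity of the determinant then forces most of these averages to be almost degenerate. We exploit this by changing the geometry on each ball, using an automorphism of the free nilpotent group. This is in the spirit of affine normalisation in Monge–Ampère theory [CG]. Each such step gains a factor $1/2$, and iteration gives Theorem 1.

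## 2. Local geometry

### 2.1. Lifting

Let $\mathfrak g$ be the free Lie algebra on $Y_0,\dots,Y_m$, with the above weights, modulo commutators of weight greater than $s$. Identify its group $\mathbb G$ with $\mathfrak g=\mathbb R^N$ by the exponential map. The dilations $\Delta_r$ have Jacobian $r^Q$, with $Q\ge3$.

Fix a Euclidean norm $|\cdot|$ for which the layers are orthogonal. Define $\|g\|$ by $|\Delta_{1/\|g\|}g|=1$, and put $D_R=\{\|g\|<R\}$. Let $Y_g$ be the left-invariant field generated by $g$. A constant is **universal** if it depends only on $\mathbb G$.

We use the Rothschild–Stein lifting and approximation theorem ([RS]; see [BB] for a full treatment with drift). Near any $x_0\in\Omega$, the fields lift to
$$\widetilde X_i=X_i+\sum_l\lambda_{il}(x,\xi)\partial_{\xi_l}$$
on a neighbourhood of $(x_0,0)$ in $\mathbb R^N$, with the following property. Drop the tildes. For $g\in\mathfrak g$, let $X_g$ be the corresponding combination of commutators of weight at most $s$, and put
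$$\Phi_{z,r}(g)=\exp(X_{\Delta_rg})z.$$
For every $R$ and all small $r$, this is a diffeomorphism of $D_R$ onto a neighbourhood of $z$. For every $k$,
$$\Phi_{z,r}^*X_{\Delta_rg}=Y_g+O(r|g|)\quad\text{in }C^k(D_R),\tag{2.1}$$
locally uniformly in $z$. All lifted points below lie in a fixed small neighbourhood of $(x_0,0)$.

We also need one variant. Suppose $X_0=-\partial_t$, and $X_1,\dots,X_m$ are time-independent and bracket generating in space. We may then lift only $X_1,\dots,X_m$ and take $\mathbb G=\mathbb R\times\mathbb G'$, where $\mathbb G'$ is free nilpotent on $m$ generators. All arguments below apply unchanged to this model.

### 2.2. Frames

A **frame** is a positive definite $m\times m$ matrix $c$. By freeness, the map $Y_0\mapsto Y_0$, $Y_j\mapsto\sum_i(c^{1/2})_{ij}Y_i$ extends to an automorphism $\Theta_c$ that commutes with dilations. Put
$$X^c\phi=c^{1/2}X\phi,\qquad \Phi^c_{z,r}=\Phi_{z,r}\circ\Theta_c,\qquad B_c(z,r)=\Phi^c_{z,r}(D_1),$$
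and define $d_c(z,\Phi^c_{z,r}(g))=r\|g\|$. Reversing a flow gives
$$y=\Phi^c_{z,r}(g)\iff z=\Phi^c_{y,r}(g^{-1}),\tag{2.2}$$
so $d_c$ is symmetric.

Let $\kappa(c)=\max(\|c\|,\|c^{-1}\|)$. The linear maps $\Theta_c^{\pm1}$ have norms at most $C\kappa(c)^s$, and $\Theta_cD_R\subset D_{C\kappa(c)R}$. Hence (2.1), used at radius $C\kappa(c)r$, gives the same approximation for $\Phi^c_{z,r}$ with error $O(\kappa(c)^Mr)$, where $M\ge1$ is universal. Set
$$r(c)=r_0\,\kappa(c)^{-M},$$
and call $B_c(z,r)$ **admissible** if $r\le r(c)$.

Choose $r_0$ small, depending on the fields. Then the following hold with universal constants, for radii up to a large universal multiple of $r(c)$. Here $\varepsilon=r/r(c)$, the charts are considered on a large universal ball $D_R$, and the constants in $O(\varepsilon)$ may be taken as small as we wish.

* **(G1)** $(\Phi^c_{z,r})^*X_{\Delta_r\Theta_cg}=Y_g+O(\varepsilon|g|)$ in $C^2$.
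* **(G2)** The Jacobian of $\Phi^c_{z,r}$ is $J_c(z)r^Q(1+O(\varepsilon))$, and $J_c=J_c(z)(1+O(\varepsilon))$ on $B_c(z,r)$. Here $J_c=|\det\Theta_c|\,J_I$, with $J_I$ smooth and positive.
* **(G3)** $d_c$ satisfies a quasi-triangle inequality. If $x\in B_c(z,Cr)$ and $d_c(x,y)\le r$, then
$$|(\Phi^c_{z,r})^{-1}x-(\Phi^c_{z,r})^{-1}y|\le Cd_c(x,y)/r.$$

To obtain (G3), write $y=\Phi^c_{x,r}(h)$. By (G1), in the chart centred at $z$ the point $y$ is reached from $x$ by the time-one flow of $Y_h+O(\varepsilon|h|)$, and $|h|\le\|h\|\le1$.

If $k^{-1}c\le c'\le kc$, then $d_{c'}\asymp d_c$ and $J_{c'}\asymp J_c$, with constants depending only on $k$ and $\mathbb G$.

### 2.3. Coverings

A **bump** on $B_c(z,r)$ is a smooth function $0\le\zeta\le1$, compactly supported in that ball, whose first and second derivatives along the fields $X_{\Delta_r\Theta_cg}$, $|g|\le1$, are universally bounded. Thus $|\zeta(x)-\zeta(y)|\le Cd_c(x,y)/r$. By (G1), fixed cutoffs on $\mathbb G$ give bumps.

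By (G2) and (G3), the standard covering arguments for spaces of homogeneous type [CW] apply locally in each frame, with universal constants. We use two consequences.

**(P)** A set can be covered by boundedly overlapping balls of a given admissible radius, centred in the set, carrying bumps whose sum is at least 1 on the set.

**(W)** Let $B=B_c(z,r)$ be admissible. Let $f\ge0$ be supported in a universal multiple of $B$, with $\int f\le\delta t|B|$ and $\delta$ small. Let $O$ be the union of all balls of radius at most $r$ on which the mean of $f$ exceeds $t$. The maximal inequality and the Whitney decomposition give balls $W_i=B_c(x_i,\varrho_i)$ and bumps $\psi_i$ on them such that:

* $\sum\psi_i=1_O$ and $\sum\varrho_i^Q\le C\delta r^Q$;
* the mean of $f$ on $B_c(x_i,\varrho)$ is at most $Ct$ for $\varrho_i\le\varrho\le r$;
* the balls $W_i^*=B_c(x_i,C_1\varrho_i)$ have bounded overlap.

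Here $C_1$ is universal and so large that $W_i^*$ contains every ball of radius at most $\varrho_i$ that meets $W_i$.

## 3. Proof of Theorem 1

We work in the lifted space until the last step. Unmarked constants are universal unless stated otherwise.

Fix a Borel field $a\ge0$. A **piece** on an admissible ball $B=B_c(z,r)$ is a pair $(\mu,\nu)$ of finite nonnegative measures carried by $B$ such that $\big(1+\operatorname{tr}(c^{-1}a)\big)\mu\le\nu$ and
$$\Big|\int L_a\phi\,d\mu\Big|\le\int\big(r^{-2}|\phi|+r^{-1}|X^c\phi|\big)\,d\nu\qquad\text{for all smooth }\phi.\tag{3.1}$$

**Lemma 1 (localisation).** Let $(\mu,\nu)$ be a piece on $B_c(z,r)$. Let $\zeta$ be a bump on an admissible ball $B'=B_{c'}(z',r')$, where $r'\le r$ and $c\le k^2c'$ with $k\ge1$. Then $(\zeta\mu,\nu')$ is a piece on $B'$, where
$$\nu'=C\,1_{B'}\Big[\big(1+\operatorname{tr}(c'^{-1}a)\big)\mu+k\frac{r'}r\nu\Big].$$

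*Proof.* Use the identity
$$\zeta L_a\phi=L_a(\zeta\phi)-2aX\zeta\cdot X\phi-\phi L_a\zeta.$$
The last two terms are bounded by $C\big(1+\operatorname{tr}(c'^{-1}a)\big)\big(r'^{-2}|\phi|+r'^{-1}|X^{c'}\phi|\big)1_{B'}$. For the first term, apply (3.1) and $|X^c(\zeta\phi)|\le k|X^{c'}(\zeta\phi)|$. ∎

For a piece and a bounded Borel function $\phi\ge0$, define the $(m+1)\times(m+1)$ block diagonal matrix
$$A(\phi)=\operatorname{diag}\Big(\int\phi\,d\mu,\ \int\phi\,c^{-1/2}ac^{-1/2}\,d\mu\Big).$$
Then $\operatorname{tr}A(\phi)\le\int\phi\,d\nu$. Put $\Psi(A)=(\det A)^\gamma$. On nonnegative matrices, $\Psi$ is monotone, homogeneous of degree one and superadditive, and $\Psi(A)\le\gamma\operatorname{tr}A$.

A **$\delta$-family** for $B$ is a countable family of Borel functions $\phi_j\ge0$ with $\sum\phi_j\le1$. Each $\phi_j$ must vanish outside a ball $B_j=B_c(y_j,r_j)$ that meets $B$, and we require $\sum r_j^Q\le\delta r^Q$.

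**Lemma 2 (strict loss).** For every $\epsilon\in(0,1)$ there is $\delta_1\in(0,1)$, depending only on $\epsilon$ and $\mathbb G$, with the following property. If a piece satisfies $\Psi(A(1))\ge\epsilon\|\nu\|$, then every $\delta_1$-family satisfies
$$\sum_j\Psi(A(\phi_j))\le(1-\delta_1)\Psi(A(1)).$$

*Proof.* In this proof constants may depend on $\epsilon$. Replace the fields by $rX^c_i$ and $r^2X_0$, replace $a$ by $c^{-1/2}ac^{-1/2}$, and multiply the measures by constants. We may then assume
$$c=I,\qquad r=1,\qquad \|\nu\|=1,\qquad J\asymp1,\qquad |B(x,\varrho)|\asymp\varrho^Q.$$
The errors in (G1) and (G2) at radius $\varrho$ are $O(\varrho)$.

Suppose that a $\delta$-family, which we may take finite, satisfies $\sum\Psi(A(\phi_j))>(1-\delta)\Psi(A(1))$. We show that this is impossible for small $\delta$.

*Step 1: the local averages of $a$ are almost constant.* The matrix $\bar A=A(1)$ has trace at most 1 and determinant at least $\epsilon^{m+1}$. So its eigenvalues lie in $[\epsilon^{m+1},1]$. In particular $\|\mu\|\ge\epsilon^{m+1}$, and $\bar a=\|\mu\|^{-1}\int a\,d\mu$ lies in a compact set of positive definite matrices determined by $\epsilon$.

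Put $\phi_0=1-\sum_{j\ge1}\phi_j$, $A_j=\bar A^{-1/2}A(\phi_j)\bar A^{-1/2}$ and $t_j=\gamma\operatorname{tr}A_j$. Since $\sum_{j\ge0}t_j=1$, our supposition gives
$$t_0+\sum_{j\ge1}\big(t_j-\Psi(A_j)\big)\le\delta.$$
The geometric mean has a unique, nondegenerate maximum on the simplex. Therefore $|A_j-t_jI|^2\le Ct_j(t_j-\Psi(A_j))$, and Cauchy–Schwarz gives $\sum_{j\ge1}|A_j-t_jI|\le C\sqrt\delta$. It follows that
$$\int\phi_0(1+\operatorname{tr}a)\,d\mu\le C\delta,\qquad \sum_{j\ge1}\Big|\int\phi_j(\bar a-a)\,d\mu\Big|\le C\sqrt\delta.\tag{3.2}$$

Let $\sigma=(\bar a-a)\mu$. Obtain $\sigma_j$ from $\phi_j\sigma$ by subtracting a point mass at $y_j$ with the same integral. Then
$$\sigma=\sigma_0+\sum_{j\ge1}\sigma_j,\qquad\|\sigma_0\|\le C\sqrt\delta,\qquad\sum_{j\ge1}\|\sigma_j\|\le C,\tag{3.3}$$
and each $\sigma_j$ with $j\ge1$ is carried by $B_j$ and has integral zero.

*Step 2: a representation of $\mu$.* The operator $\mathcal L=\sum\bar a_{ij}Y_iY_j+Y_0$ and its transpose are hypoelliptic by Hörmander's theorem, and homogeneous of degree $2<Q$. By [Fo, Theorem 2.1], $\mathcal L$ has a fundamental solution $\Gamma$ that is smooth away from the identity and homogeneous of degree $2-Q$. The bounds on $\Gamma$ are uniform in $\bar a$, because $\Theta_{\bar a}$ conjugates $\mathcal L$ to $\sum Y_i^2+Y_0$.

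Fix $\chi\in C_c^\infty(D_1)$ equal to 1 near the identity, and set
$$\varphi=\mathcal L[(1-\chi)\Gamma],\qquad\omega=(\chi-\chi\circ\Delta_2)\Gamma.$$
Both functions belong to $C_c^\infty(D_1)$, and
$$\int\varphi=1,\qquad 2^Q\varphi\circ\Delta_2-\varphi=\mathcal L\omega.$$

For $F\in C_c^\infty(D_1)$ and $l\ge0$, define the kernel
$$F_l(x,y)=J(x)^{-1}2^{lQ}F\big(\Phi_{x,2^{-l}}^{-1}(y)\big).$$
It is supported in $\{d(x,y)<2^{-l}\}$ and bounded by $C2^{lQ}$. By (2.2), (G2) and (G3), it is $C2^{l(Q+1)}$-Lipschitz for $d$ in each variable, and its integral in either variable is $\int F+O(2^{-l})$.

Put $P_l\mu(x)=\int\varphi_l(x,y)\,d\mu(y)$, so that
$$P_{l+1}\mu(x)-P_l\mu(x)=\int(\mathcal L\omega)_l(x,y)\,d\mu(y).$$
Test (3.1) with $\phi=4^{-l}\omega_l(x,\cdot)$ and use (G1). With $Y^2\omega=(Y_iY_j\omega)_{i,j}$, this gives
$$\Big|\int\big[a(y):(Y^2\omega)_l(x,y)+(Y_0\omega)_l(x,y)\big]\,d\mu(y)\Big|\le C2^{-l}2^{lQ}\nu(B(x,2^{-l})).$$
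The right side has $L^1(dx)$ norm at most $C2^{-l}$. Subtracting and summing over $k\le l<k'$, we obtain
$$P_k\mu=P_{k'}\mu-\mathsf T\sigma+e,\qquad\|e\|_{L^1}\le C2^{-k},\tag{3.4}$$
where
$$\mathsf T\sigma(x)=\sum_{k\le l<k'}\int(Y^2\omega)_l(x,y):d\sigma(y).$$

*Step 3: $\mathsf T\sigma$ and $P_{k'}\mu$ are small in measure.* Multiply the kernels of $\mathsf T$, in each variable, by a unit-scale cutoff equal to 1 on a large multiple of $B$. This changes neither $\mathsf T\sigma$ nor the kernel bounds.

Since $\int Y^2\omega=0$, the kernel of the $l$-th summand $\mathsf T_l$ has integral $O(2^{-l})$ in each variable. The Lipschitz bounds and Schur's test give
$$\|\mathsf T_l\mathsf T_{l'}^*\|+\|\mathsf T_l^*\mathsf T_{l'}\|\le C2^{-|l-l'|}.$$
By the Cotlar–Stein lemma, $\mathsf T$ is bounded on $L^2$, uniformly in $k,k'$. Its kernel $H$ satisfies
$$|H(x,y)-H(x,y')|\le C\frac{d(y,y')}{d(x,y)^{Q+1}}\qquad\text{when }d(x,y)\ge Cd(y,y').$$
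The Calderón–Zygmund theorem [CW] now gives a uniform weak $(1,1)$ bound. Only the local geometry is needed, since the bound is trivial at heights below a constant times the $L^1$ norm. The bound extends to measures because $H$ is continuous.

For $j\ge1$ and large $R$, cancellation gives
$$\int_{d(x,y_j)>Rr_j}|\mathsf T\sigma_j|\,dx\le CR^{-1}\|\sigma_j\|.$$
Take $R=\delta^{-1/(2Q)}$. The balls $B(y_j,Rr_j)$ then have total volume at most $C\sqrt\delta$.

Choose $k'>k$ with $2^{-k'}\le\min_jr_j$. Outside these balls, $P_{k'}\mu=P_{k'}(\phi_0\mu)$, and this function has $L^1$ norm at most $C\delta$ by (3.2). Together with (3.3), this yields, for $0<t<1$,
$$|\{|P_{k'}\mu-\mathsf T\sigma|>t\}|\le Ct^{-1}\delta^{1/(2Q)}.\tag{3.5}$$

*Step 4: conclusion.* The function $P_k\mu$ is bounded by $C2^{kQ}$ and supported in a set of bounded volume. Its integral is $\|\mu\|+O(2^{-k})$. By (3.4) and (3.5),
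$$\epsilon^{m+1}\le\|\mu\|\le C2^{-k}+Ct+C2^{kQ}t^{-1}\delta^{1/(2Q)}.$$
Choose $k$ large, then $t$ small, then $\delta$ small. This is a contradiction. ∎

**Lemma 3 (concentration forces degeneracy).** Let $V(\delta)$ be the supremum of $\|\nu\|^{-1}\sum_j\Psi(A(\phi_j))$ over all nonzero pieces and all $\delta$-families, for all coefficient fields and all systems with model group $\mathbb G$. Then $V(\delta)\to0$ as $\delta\to0$.

*Proof.* The function $V$ is nondecreasing and at most 1. Fix $\epsilon\in(0,1)$ and take $\delta_1$ from Lemma 2. Given a $\delta$-family with $\delta$ small, apply (W) to $f=\sum1_{B_j}$ at height $t=\sqrt\delta$. Every $B_j$ lies in $O$. The $\psi_i$ whose balls meet $B$ form a $C\sqrt\delta$-family, and the others have $A(\psi_i)=0$.

If $B_j$ meets $W_i$, then $r_j\le\varrho_i$. Otherwise the mean of $f$ on $B_c(x_i,Cr_j)$ would be bounded below, contrary to (W). Hence $B_j\subset W_i^*$, and
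$$\sum_{j:\,B_j\cap W_i\ne\emptyset}r_j^Q\le C\sqrt\delta\,\varrho_i^Q.\tag{3.6}$$

By Lemma 1, $(\psi_i\mu,C1_{W_i}\nu)$ is a piece on $W_i$. If $C\sqrt\delta\le\delta_1$, then
$$\sum_j\Psi(A(\psi_i\phi_j))\le(1-\delta_1)\Psi(A(\psi_i))+C\delta_1\epsilon\,\nu(W_i).\tag{3.7}$$
Indeed, if this piece satisfies the hypothesis of Lemma 2, use that lemma and (3.6). Otherwise $\Psi(A(\psi_i))\le C\epsilon\nu(W_i)$, and superadditivity gives (3.7).

Next, $\Psi(A(\psi_i\phi_j))\ge(\inf_{B_j}\psi_i)\Psi(A(\phi_j))$. We have $\sum_i\psi_i(y_j)=1$, with boundedly many nonzero terms. The Lipschitz bound for bumps and (3.6) therefore give
$$\sum_i\inf_{B_j}\psi_i\ge1-C\delta^{1/(2Q)}.$$
Sum (3.7) over $i$ and take the supremum:
$$\big(1-C\delta^{1/(2Q)}\big)V(\delta)\le(1-\delta_1)V(C\sqrt\delta)+C\delta_1\epsilon.$$
Letting $\delta\to0$ gives $V(0+)\le C\epsilon$. Since $\epsilon$ was arbitrary, $V(0+)=0$. ∎

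**Proposition 4.** There is a universal $\theta>0$ such that every piece on $B=B_c(z,r)$ and every Borel set $E\subset B$ satisfy
$$\int_E(\det a)^\gamma\,d\mu\le C\Big(\frac{|E|}{|B|}\Big)^\theta(\det c)^\gamma\|\nu\|.$$

*Proof.* Consider all pieces with $\mu\neq0$ carried by a fixed small compact neighbourhood of the base point. Admissible balls meeting that neighbourhood stay in the region where (G1)–(G3) hold, if $r_0$ is small. Let $S(t)$ be the supremum of
$$\frac{\int_E(\det a)^\gamma\,d\mu}{(\det c)^\gamma\|\nu\|}$$
over these pieces, in all frames, and over open sets $E\subset B$ with $|E|\le t|B|$. The arithmetic–geometric mean inequality gives $S\le1$. It suffices to find universal $\delta>0$ and $C_*\ge2$ such that
$$S(t)\le\tfrac12S(C_*t)\qquad\text{for }t<\delta.\tag{3.8}$$
Iteration then gives $S(t)\le Ct^\theta$ with $\theta=\log2/\log C_*$, and outer regularity handles Borel sets.

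*Decomposition.* Fix a piece and an open set $E$ as above. Apply (W) to $1_E$ at height $t/\delta<1$, and keep the balls $W_i$ that meet $E$. They cover $E$. Put
$$A_i=A(1_{W_i^*}),\qquad n_i=\nu(W_i^*),$$
and discard indices with $n_i=0$. After division by the overlap constant, the functions $1_{W_i^*}$ form a $C\delta$-family. Thus
$$\sum_i\Psi(A_i)\le CV(C\delta)\|\nu\|,\qquad\sum_in_i\le C\|\nu\|.\tag{3.9}$$

*New frames.* For $\eta\in(0,1)$ to be chosen, put
$$h_i=\mu(W_i^*)+\eta n_i,\qquad c_i=\frac1{h_i}\Big(\int_{W_i^*}a\,d\mu+\eta n_ic\Big).$$
Since $\operatorname{tr}A_i\le n_i$, we have $\frac\eta2c\le c_i\le\frac2\eta c$. The definition of $c_i$ also gives
$$\int_{W_i^*}\big(1+\operatorname{tr}(c_i^{-1}a)\big)\,d\mu\le(m+1)h_i,\tag{3.10}$$
$$h_i\Big(\frac{\det c_i}{\det c}\Big)^\gamma=\Psi(A_i+\eta n_iI)\le\Psi(A_i)+C\eta^\gamma n_i.\tag{3.11}$$
The last inequality follows from $\det(A_i+\eta n_iI)\le\det A_i+C\eta n_i^{m+1}$.

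*New pieces.* By (P), cover $W_i$ with balls $B_{il}=B_{c_i}(z_{il},\tau\varrho_i)$ carrying bumps $\zeta_{il}$. Choose $\tau=\tau(\eta)$ so small that
$$\tau\le\min\{(\eta/2)^M,\eta^{3/2}\}\qquad\text{and}\qquad B_{il}\subset W_i^*.$$
These balls are admissible, since $\kappa(c_i)\le(2/\eta)\kappa(c)$ and $\varrho_i\le r$. Their overlap in $l$ is universally bounded, independently of $\eta$, because (P) is applied in the frame $c_i$.

Lemma 1, with $k=(2/\eta)^{1/2}$, gives pieces $(\zeta_{il}\mu,\nu_{il})$ on $B_{il}$. By (3.10),
$$\sum_l\|\nu_{il}\|\le C(h_i+\eta^{-1/2}\tau n_i)\le Ch_i.$$
Combining this with (3.9) and (3.11),
$$\sum_{i,l}(\det c_i)^\gamma\|\nu_{il}\|\le C\big(V(C\delta)+\eta^\gamma\big)(\det c)^\gamma\|\nu\|.$$
By Lemma 3, we can fix universal $\delta$ and $\eta$ so that $C(V(C\delta)+\eta^\gamma)\le\frac12$.

Finally, $|B_{il}|\ge C_\eta^{-1}|W_i^*|$, so (W) gives
$$|E\cap B_{il}|\le C(t/\delta)|W_i^*|\le C_*t|B_{il}|.$$
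Since $\sum_{i,l}\zeta_{il}\ge1$ on $E$, applying the definition of $S$ to each new piece proves (3.8). ∎

Set $q_0=\max(Q,1/\theta)$. For $q>q_0$, apply Proposition 4 to the level sets of $f$, use Chebyshev's inequality, and integrate over levels. For a piece on $B_I(z,r)$ this gives
$$\int f(\det a)^\gamma\,d\mu\le Cr^{-Q/q}\|f\|_{L^q(B_I(z,r))}\|\nu\|.\tag{3.12}$$
From now on constants may depend on $q$ and on the fields.

*Proof of Theorem 1.* Lift near a point of $K$. For a compactly supported test function on the lifted space, put $\mathcal I\phi(x)=\int\phi(x,\xi)\,d\xi$. Integration by parts in $\xi$ gives $\mathcal I(\widetilde X_i\phi)=X_i\mathcal I\phi-\mathcal I(e_i\phi)$, with smooth $e_i$. Applying this once and twice, we get
$$|X\mathcal I\phi|\le C\,\mathcal I(|\phi|+|\widetilde X\phi|),$$
$$|\mathcal I(\widetilde L_a\phi)-L_a\mathcal I\phi|\le C(1+\operatorname{tr}a)\,\mathcal I(|\phi|+|\widetilde X\phi|).$$
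So $\mu\otimes d\xi$ and $C\nu\otimes d\xi$ satisfy the hypothesis of the theorem for the lifted fields and compactly supported test functions. Multiplying by a bump, as in Lemma 1, produces a piece on a ball of fixed radius. Now (3.12) and Fubini's theorem give the estimate near the chosen point. A finite covering of $K$ completes the proof. ∎

## 4. Barriers and maximum principles

From now on we use only the frame $I$, and write $B(z,r)$ and $d$. The next lemma is a convex duality argument of the type used in [FV].

**Lemma 5 (smooth barriers).** Let $\mathcal C$ be a compact convex set of pairs $(a,b)$ with $a\ge0$. Let $K\subset\Omega$ be compact, and suppose some smooth $w_0$ satisfies $L_{a,b}w_0\ge1$ on $K\times\mathcal C$. For every continuous $f\ge0$ on $K$ and every $\eta>0$, there is a smooth $w$ with
$$0<w<C\|f\|_{L^q(K)}+\eta,\qquad L_{a,b}w<-(\det a)^\gamma f\qquad\text{on }K\times\mathcal C.$$
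In the lifted space, the conclusion holds for $K=\overline{B(z,r)}$ and all small $r$, with $C$ replaced by $Cr^{2-Q/q}$.

*Proof.* Suppose there is no such $w$ with upper bound $k>0$. Then the affine space
$$\{(-L_{a,b}w-(\det a)^\gamma f,\ w,\ k-w):w\in C^\infty\}$$
misses the open cone of strictly positive elements of $C(K\times\mathcal C)\times C(K)\times C(K)$. By Hahn–Banach, there are nonnegative measures $\pi,\nu_1,\nu_2$, not all zero, such that
$$\int L_{a,b}w\,d\pi=\int w\,d(\nu_1-\nu_2)\ \text{ for all }w,\qquad k\|\nu_2\|\le\int(\det a)^\gamma f\,d\pi.$$
Taking $w=1$ gives $\|\nu_1\|=\|\nu_2\|$. Taking $w=w_0$ gives $\|\pi\|\le2\sup_K|w_0|\,\|\nu_2\|$. In particular $\nu_2\neq0$.

Let $\mu$ be the marginal of $\pi$ on $K$, and $a(x)$ the conditional mean of $a$. Theorem 1 applies with $\nu=\nu_1+\nu_2+C\mu$. By concavity of $\det^\gamma$, we get $k\le C\|f\|_{L^q(K)}$. This proves the first assertion.

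For a lifted ball, let $g_0:\mathbb G\to\mathbb R$ be the homomorphism with $Y_0g_0=1$ and $Y_ig_0=0$ for $i\ge1$. By (2.1), we may take $w_0=2r^2g_0\circ\Phi_{z,r}^{-1}$. Then $\|\mu\|\le Cr^2\|\nu_2\|$. Apply (3.12) on $B(z,2r)$ with $\nu=C(\mu+r^2\nu_1+r^2\nu_2)$. ∎

For the coefficient set defining $\mathcal P^\pm$, a constant multiple of $w$ satisfies $\mathcal P^+w<-f$. If $\mathcal P^-u\le f$, then $u+w$ is a supersolution. If $\mathcal P^+u\ge-f$, then $u-w$ is a subsolution.

The next lemma extends Bony's propagation principle [Bo] to $\mathcal P^-$. We use the classical invariance criterion [CLSW, Chapter 4]: a closed set $F$ is forward invariant under a smooth field $Z$ if $Z\phi(x)\le0$ whenever $\phi$ is smooth and $\phi|_F$ has a local maximum at $x$.

**Lemma 6 (propagation).** Let $F$ be either

(i) the zero set of a nonnegative supersolution $u$, or

(ii) the support of the spatial marginal of a compactly supported measure $\pi\ge0$ on triples $(x,a,b)$, with $\lambda I\le a\le\Lambda I$ and $|b|\le\Lambda$, such that $\int L_{a,b}w\,d\pi=0$ for all smooth $w$.

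Then $\mathcal R(x)\subset F$ for every $x\in F$.

*Proof.* We first show:
$$\text{if }\phi|_F\text{ has a local maximum at }x\in F,\text{ then }\mathcal P^-\phi(x)\le0.\tag{4.1}$$
Suppose not. Normalise $\phi(x)=0$ and subtract $|y-x|^4$. On a small closed Euclidean ball $\mathsf B$ about $x$ we then have $\mathcal P^-\phi>0$, and $\phi<0$ on $F\cap\partial\mathsf B$.

In case (i), for small $\epsilon>0$ the function $u-\epsilon\phi$ is positive on $\partial\mathsf B$ and zero at $x$. It has an interior minimum, which contradicts the supersolution property.

In case (ii), let $h$ be smooth, convex, zero on $(-\infty,-\epsilon]$ and strictly increasing afterwards. For small $\epsilon$, the function $w=h(\phi)1_{\mathsf B}$ is smooth near $F$. It satisfies $L_{a,b}w\ge0$ on $F$, strictly near $x$. This contradicts $\int L_{a,b}w\,d\pi=0$. So (4.1) holds.

Now let $\phi|_F$ have the local maximum $0$ at $x$. Applying (4.1) to $e^{k\phi}$ and letting $k\to\infty$ gives $X\phi(x)=0$. Hence $F$ is invariant under every field $\xi\cdot X=\sum_{i\ge1}\xi_iX_i$.

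For small fixed $\eta$ and any $\epsilon>0$, put
$$\psi(y)=\max_{|\xi|\le\eta}\big\{\phi(e^{\xi\cdot X}y)-\epsilon|\xi|^2\big\}.$$
At $y=x$ the expression in braces is at most $-\epsilon|\xi|^2$, so it has a unique, nondegenerate maximum at $\xi=0$. By the implicit function theorem, $\psi$ is smooth near $x$, and $D\psi(x)=D\phi(x)$.

By invariance, $\psi\le0=\psi(x)$ on $F$ near $x$. Also $\psi(e^{\xi\cdot X}x)\ge-\epsilon|\xi|^2$, so $(\xi\cdot X)^2\psi(x)\ge-2\epsilon|\xi|^2$. Now (4.1) gives
$$0\ge\mathcal P^-\psi(x)\ge X_0\phi(x)-2m\Lambda\epsilon.$$
Thus $X_0\phi(x)\le0$. The invariance criterion therefore applies to every field in the definition of $\mathcal R$. ∎

*Proof of Theorem 2.* (a) Some smooth $w_0$ satisfies $\mathcal P^-w_0\ge1$ on $\overline D$. Otherwise Hahn–Banach would give a probability measure $\pi$ as in Lemma 6(ii), and $\overline D$ would contain an attainable set.

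Let $k=\sup_{\partial D}u$ and $\eta>0$. Choose $f'\in C_c(D)$ with $0\le f'\le f$ and $f'=f$ on the compact set $\{u\ge k+\eta\}$. Lemma 5 gives $w$ with $0<w<C\|f\|_{L^q}+\eta$ and $\mathcal P^+w<-f'$. If $\max(u-w)>k+\eta$, the maximum is attained at an interior point where $f'=f$. This contradicts $\mathcal P^+u\ge-f$. Let $\eta\to0$.

(b) Let $f=\det(-D_H^2u)^{1/m}$ where $D_H^2u\le0$, and $f=0$ elsewhere. This function is continuous. Define $k$ and $f'$ as in (a). Apply Lemma 5 to $mf'$, with $\mathcal C=\{(a,0):a\ge0,\ \operatorname{tr}a=1\}$. For $w_0$, take half the squared norm of the first-layer coordinates.

On $\mathcal C$ we have $(\det a)^\gamma\ge(\det a)^{1/m}$, so
$$a:D_H^2w<-m(\det a)^{1/m}f'.$$
Hence $D_H^2w<0$. Taking $a$ proportional to $(-D_H^2w)^{-1}$ gives $\det(-D_H^2w)^{1/m}>f'$. At an interior maximum of $u-w$ we have $D_H^2u\le D_H^2w$, and therefore $f>f'$. Conclude as in (a). ∎

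## 5. Proof of Theorem 3

Viscosity inequalities pass to the lifted space. Suppose $\phi(x',\xi')$ touches $u(x')$ from below at $(x,\xi)$, and put $\phi_\epsilon=\phi-\epsilon|\xi'-\xi|^2$. The function $\psi(x')=\max_{|\xi'-\xi|\le\eta}\phi_\epsilon(x',\xi')$ is smooth near $x$, as in Lemma 6. It touches $u$ from below and $\phi_\epsilon$ from above. Hence
$$\widetilde{\mathcal P}^-\phi_\epsilon(x,\xi)\le\mathcal P^-\psi(x)\le f(x),$$
and we let $\epsilon\to0$.

Through Proposition 9 we work in the lifted space, with small radii. Constants are independent of the centre and the radius.

**Lemma 7.** Let $u$ be a subsolution in $B(z,r)$.

(a) If $u\le k$ with $k>0$, then $u(z)\le Ck\big(r^{-Q}|\{u>0\}\cap B(z,r)|\big)^{1/q}$.

(b) For every $p>0$,
$$\sup_{B(z,r/2)}u\le C_p\Big(r^{-Q}\int_{B(z,r)}(u^+)^p\Big)^{1/p}.$$

*Proof.* Let $\zeta$ be a bump on $B(z,r)$ equal to 1 on $B(z,r/2)$.

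(a) For $\eta>0$, the set $F=\{u\ge\eta\}\cap\operatorname{supp}\zeta$ is compact. Choose a continuous $f\ge0$ with $f\ge\mathcal P^+(-k\zeta)$ on $F$ and $\|f\|_{L^q}\le Ckr^{-2}(|F|+\eta)^{1/q}$. Lemma 5 gives $w$ with $\mathcal P^+w<-f$ and $0<w<Cr^{2-Q/q}\|f\|_{L^q}+\eta$.

Put $\phi=k(1-\zeta)+w$. If $\sup(u-\phi)>\eta$, the supremum is attained in $F$. There $\mathcal P^+\phi<0$, a contradiction. So $u(z)\le w(z)+\eta$. Let $\eta\to0$.

(b) Put $k(t)=\sup_{\{\zeta\ge t\}}u^+$. Let $\frac12\le t'<t\le1$ and $\zeta(y)\ge t$. Then $B(y,\varrho)\subset\{\zeta\ge t'\}$ for $\varrho=(t-t')r/C$. Apply (a) to $u-k(t')/2$ on this ball. Either $u(y)\le\frac34k(t')$, or the set $\{u>k(t')/2\}$ fills a fixed fraction of the ball. In both cases, Chebyshev's inequality gives
$$k(t)\le\tfrac34k(t')+C(t-t')^{-Q/p}\Big(r^{-Q}\int_{B(z,r)}(u^+)^p\Big)^{1/p}.$$
Iterate along $t_j=(1+\tau^j)/2$, where $\tau<1$ satisfies $\frac34\tau^{-Q/p}<1$. ∎

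On $\mathbb G$, attainable sets refer to the fields $Y_i$, so $\mathcal R(g)=g\mathcal R(e)$. The interior $\mathcal S$ of $\mathcal R(e)$ is nonempty by Krener's theorem [Kr].

**Lemma 8 (growth).** Let $\mathsf K\subset\mathbb G$ be compact. Let $O\subset\mathbb G$ be a bounded open set that meets $\mathcal R(g)$ for every $g\in\mathsf K$. There are $\epsilon\in(0,1)$ and $R$ such that the following holds for all small $r$, all $t>0$ and all nonnegative supersolutions $u$ in $B(z,Rr)$. If $\{u\le t\}$ has density at most $\epsilon$ in $\Phi_{z,r}(O)$, then $u>\epsilon t$ on $\Phi_{z,r}(\mathsf K)$.

*Proof.* Otherwise there are counterexamples $u_j$ with $t=1$, $\epsilon=1/j$, $R=j$, and $r_j$ tending to zero as fast as we wish. Put $v_j=\min(u_j\circ\Phi_{z_j,r_j},1)$.

By (2.1) and stability of viscosity supersolutions [CIL, Section 6], the lower relaxed limit $v$ of the $v_j$ is a nonnegative supersolution on $\mathbb G$. It vanishes at some $g\in\mathsf K$. Lemma 7(a), applied to $1-u_j$ on balls of radius comparable to $r_j$, shows that $v_j\to1$ locally uniformly in $O$. So $v=1$ on $O$. But $v=0$ on $\mathcal R(g)$ by Lemma 6, a contradiction. ∎

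**Proposition 9 (local weak Harnack inequality).** Let $\mathsf K\subset\mathcal S^{-1}$ be compact and nonempty. There are $\beta,p,R,C>0$ such that, for small $r$, if $u\ge0$ and $\mathcal P^-u\le f$ in $B(z,Rr)$, then
$$\Big(r^{-Q}\int_{B(z,\beta r)}u^p\Big)^{1/p}\le C\Big(\inf_{\Phi_{z,r}(\mathsf K)}u+r^{2-Q/q}\|f\|_{L^q(B(z,Rr))}\Big).\tag{5.1}$$
If also $\mathcal P^+u\ge-f$, the same bound holds for $\sup_{B(z,\beta r/2)}u$.

*Proof.* The last assertion follows from (5.1) and Lemma 7(b), applied to $u-w$ with $w$ from Lemma 5. To prove (5.1), add a barrier and enlarge $R$ to reduce to $f=0$. By homogeneity, assume $\inf_{\Phi_{z,r}(\mathsf K)}u<1$.

*A chain of sets at each point.* Choose a bounded open set $O$ with $\mathsf K\subset O$ and $\overline O\subset\mathcal S^{-1}$. For small $\rho\le\frac12$ we have $\overline O^{\,-1}\Delta_\rho O\subset\mathcal S$. Thus Lemma 8 applies to the compact set $\overline O$ and the open set $\Delta_\rho O$. Writing $O_j(y)=\Phi_{y,\rho^jr}(O)$, it gives
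$$\{u\le t\}\text{ has density}\le\epsilon\text{ in }O_{j+1}(y)\quad\Longrightarrow\quad u>\epsilon t\text{ on }O_j(y).\tag{5.2}$$

For small $\beta$ and $y\in B(z,2\beta r)$, we have $\Phi_{z,r}(\mathsf K)\subset O_0(y)$. Indeed, if $x=\Phi_{z,r}(g)$, then $\Phi_{x,r}^{-1}(y)$ is within $C\beta$ of $g^{-1}$, and (2.2) applies. Hence $\inf_{O_0(y)}u<1$.

Put $t_k=\epsilon^{-k}$. For $k\ge1$, the set $\{u\le t_k\}$ has density greater than $\epsilon$ in $O_k(y)$. Otherwise, $k$ applications of (5.2) would give $u>1$ on $O_0(y)$.

*A stopping scale.* Suppose $u(y)>t_k$. By lower semicontinuity, $u>t_k$ on $O_j(y)$ for all large $j$. Let $j\ge k$ be the largest index for which $\{u\le t_k\}$ has density greater than $\epsilon$ in $O_j(y)$. By (5.2), $u>t_{k-1}$ on $O_j(y)$. Therefore
$$\{t_{k-1}<u\le t_k\}\text{ fills a fixed fraction of the ball }B(y,C\rho^jr)\supset O_j(y).\tag{5.3}$$

*Covering.* Let $\zeta$ be a bump on $B(z,2\beta r)$ equal to 1 on $B(z,\beta r)$. Put
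$$G_k=\{\zeta>1-C_2\rho^k\},\qquad E_k=G_k\cap\{u>t_k\}.$$
If $C_2$ is large, the ball in (5.3) lies in $G_{k-1}$ whenever $y\in G_k$. For $k$ beyond a fixed index, $G_{k-1}\subset B(z,2\beta r)$. Vitali's covering lemma and (5.3) then give
$$|E_k|\le C\,|G_{k-1}\cap\{t_{k-1}<u\le t_k\}|\le C(|E_{k-1}|-|E_k|).$$
So $|E_k|\le C\vartheta^kr^Q$ for some $\vartheta<1$. Since $B(z,\beta r)\subset G_k$ for all $k$, this proves (5.1) for any $p$ with $\epsilon^{-p}\vartheta<1$. ∎

We return to the original space.

**Lemma 10.** Let $K\subset\Omega$ be compact, and let $W\subset\Omega$ be an open set that meets $\mathcal R(x)$ for every $x\in K$. If $u\ge0$ and $\mathcal P^-u\le f$ in $\Omega$, then
$$\inf_Wu\le C\big(\inf_Ku+\|f\|_{L^q(\Omega)}\big).$$

*Proof.* Otherwise there are pairs $u_j,f_j$ with $u_j\ge1$ on $W$ and $\inf_Ku_j+\|f_j\|_{L^q}\to0$. Let $v$ be the lower relaxed limit of $\min(u_j,1)$. On each small lifted ball, Lemma 5 removes $f_j$ by adding a barrier that tends uniformly to zero. Hence $v$ is a supersolution. It vanishes at a point of $K$ and equals 1 on $W$, contrary to Lemma 6. ∎

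*Proof of Theorem 3.* Fix a compact set $\mathsf K\subset\mathcal S^{-1}$ with an interior point $g$.

(a) Lift locally, and put $z'=\Phi_{z,r}(g^{-1})$. By (2.2), $z=\Phi_{z',r}(g)$. So $B(z,\beta'r)\subset\Phi_{z',r}(\mathsf K)$ and $B(z',Rr)\subset B(z,R'r)$, for fixed $\beta'$ and $R'$.

Let $u_+$ and $u_-$ be the supremum and infimum of $u$ on $B(z,R'r)$. One of $u_+-u$ and $u-u_-$ is at least $(u_+-u_-)/2$ on half of $B(z',\beta r)$. Applying (5.1) at $z'$ to that function gives
$$\operatorname{osc}_{B(z,\beta'r)}u\le(1-\eta)\operatorname{osc}_{B(z,R'r)}u+Cr^{2-Q/q}\|f\|_{L^q(\Omega)},$$
with a fixed $\eta>0$. Iteration gives a Hölder estimate for $d$. Since $d(z,y)\le C|z-y|^{1/s}$, (a) follows.

(b) Lift near $y\in K'$, and put $z=(y,0)$. For small fixed $r$, the projection $W$ of $\Phi_{z,r}(\operatorname{int}\mathsf K)$ is a nonempty open subset of $\bigcap_{x\in K}\overline{\mathcal R(x)}$. So it meets every $\mathcal R(x)$ with $x\in K$. Proposition 9 and Lemma 10 give both estimates in a neighbourhood of $y$. Cover $K'$ by finitely many such neighbourhoods.

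(c) Use the drift $-\partial_t$ and the model $\mathbb R\times\mathbb G'$. By Chow's theorem, $\mathcal S=\{g_0>0\}$. In the space variables, $d$ is locally comparable to the lifted Carnot–Carathéodory distance [NSW]. Horizontal paths lift and project with the same controls.

Proposition 9, with $\mathsf K=\{-1\}\times\{\|g'\|\le C\}$, therefore gives
$$u(t,y)\le Cu(t+\varrho^2,y')\qquad\text{for }y'\in B_X(y,\varrho),$$
provided $u$ is a nonnegative solution in $(t-R^2\varrho^2,t+R^2\varrho^2)\times B_X(y,R\varrho)$, for a fixed $R$.

Take $(t,y)$ in the earlier cylinder and $(t',y')$ in the later one. Join $y$ to $y'$ through $x$ by a horizontal path in $B_X(x,r)$ of length less than $2r$. Divide the path into $k$ equal parts, and put $\varrho^2=(t'-t)/k$. For a large fixed $k$, the last inequality applies at each step. ∎

## 6. Hypoelliptic G-diffusions

Let $\Sigma$ be a nonempty compact convex set of positive definite $m\times m$ matrices. Let $\mathfrak P$ be the set of laws under which the canonical process $B$ is a continuous martingale with absolutely continuous quadratic variation and $d\langle B\rangle_t/dt\in\Sigma$. As in [ZZ], consider on $\mathbb R^d$ the equation
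$$dZ_t=\sigma_0(Z_t)\,dt+\sum_{i,j=1}^mh_{ij}(Z_t)\,d\langle B^i,B^j\rangle_t+\sum_{j=1}^m\sigma_j(Z_t)\,dB_t^j,$$
and put
$$T_t\varphi(x)=\sup_{P\in\mathfrak P}E^P\varphi(Z_t^x).$$
The coefficients are globally Lipschitz, $h_{ij}=h_{ji}$, and $\sigma_0,\dots,\sigma_m$ are smooth. For $\mathsf a\in\Sigma$, write
$$\mathcal G^{\mathsf a}\phi=\tfrac12\sum\mathsf a_{ij}D^2\phi(\sigma_i,\sigma_j)+\Big(\sigma_0+\sum\mathsf a_{ij}h_{ij}\Big)\cdot D\phi.$$
We use the following hypotheses.

* **(H1)** The fields $X_0=\sigma_0-\partial_t$ and $X_j=\sigma_j$ are bracket generating on $\mathbb R^{1+d}$.
* **(H2)** Each $h_{ij}-\frac14\big((D\sigma_i)\sigma_j+(D\sigma_j)\sigma_i\big)$ is a combination of $\sigma_1,\dots,\sigma_m$ with locally bounded Borel coefficients.
* **(H3)** There is $V\in C^2$ with $V\ge0$, $V(x)\to\infty$ as $|x|\to\infty$, and $\mathcal G^{\mathsf a}V\le c_0(k_0-V)$ for all $\mathsf a\in\Sigma$, where $c_0,k_0>0$.
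* **(H4)** There is a point $x_*$ that can be approached arbitrarily closely from every point by the system $\dot x=\sigma_0(x)+\sum\omega_j\sigma_j(x)$, with piecewise constant controls.

Hypothesis (H2) holds for all Stratonovich equations, and for Langevin equations with nondegenerate multiplicative noise in the velocity. In the elliptic case, (H1), (H2) and (H4) are automatic.

**Theorem 4.** Assume (H1) and (H2).

(a) For bounded Borel $\varphi$, the function $T_t\varphi(x)$ is locally Hölder continuous on $(0,\infty)\times\mathbb R^d$, with local Hölder norms at most $C\|\varphi\|_\infty$.

(b) Let $\tau_R$ be the exit time from $\{|x|<R\}$. For every $T$ and $R$ there are $q,C<\infty$ such that
$$\sup_{P\in\mathfrak P}E^P\int_0^{T\wedge\tau_R}|f(t,Z^x_t)|\,dt\le C\|f\|_{L^q}.$$

(c) If (H3) and (H4) also hold, there is an invariant sublinear expectation $\widetilde{\mathbb E}$ on the bounded Borel functions such that, for some $C,\rho>0$,
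$$|T_t\varphi(x)-\widetilde{\mathbb E}[\varphi]|\le Ce^{-\rho t}(1+V(x))\sup\frac{|\varphi|}{1+V}.$$
It is the only invariant sublinear expectation $\mathcal E$ with $\mathcal E[1_{\{V>R\}}]\to0$ as $R\to\infty$.

Hypothesis (H2) cannot be dropped from (b). Take $\Sigma=[1,3]$, $dv=dB$ and $dy=(v-2)\,dt+d\langle B\rangle$, with $v_0=0$. Then (H1) holds, but the choice $d\langle B\rangle=(2-v)\,dt$ keeps $y$ constant until $|v|=1$.

*Proof.* By (H2), $\mathcal G^{\mathsf a}-\partial_t=L_{\mathsf a/2,b}$ with $b$ locally bounded, uniformly in $\mathsf a$. So (b) follows from (1.1), applied to $(T-t,Z_t)$.

(a) We use standard facts about $G$-expectation [P, DHP, DNS], none of which requires ellipticity of $\sigma$.

* On bounded Lipschitz functions, $T_t$ is a semigroup.
* For such $\varphi$, the function $u=T_t\varphi$ is a continuous viscosity solution of $\partial_tu=\sup_{\mathsf a}\mathcal G^{\mathsf a}u$.
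* The set $\mathfrak P$ is weakly compact, and $P\mapsto E^P\varphi(Z^x_t)$ is continuous for such $\varphi$. Hence the laws of $Z^x_t$ form a weakly compact set.

On bounded space-time regions, $u$ satisfies $\mathcal P^-u\le0\le\mathcal P^+u$ for suitable $\lambda,\Lambda$. Theorem 3(a) gives the Hölder bound for Lipschitz data.

By weak compactness, $T_t$ commutes with bounded decreasing limits of continuous functions. So the Hölder bound and the semigroup identity extend to bounded upper semicontinuous data.

For bounded Borel $\varphi$, inner regularity gives $T_t\varphi=\sup_\psi T_t\psi$, over upper semicontinuous $\psi$ with $\inf\varphi\le\psi\le\varphi$. This supremum preserves the Hölder bound. For $t>0$ it is a directed supremum of continuous functions, so it commutes with integration. Hence the semigroup identity also extends to Borel data.

(c) *Step 1: a common attainable point.* Say that $x$ leads to $y$ in time $t$ if $(-t,y)\in\mathcal R((0,x))$. By (H1), Krener's construction [Kr] gives a composition of $d+1$ admissible flows, starting at $(0,x_*)$, whose differential with respect to the flow times is invertible at some positive times. By the implicit function theorem, there are a neighbourhood $U$ of $x_*$, a point $y$ and an open interval $\mathcal J$ such that every point of $U$ leads to $y$ in every time $t\in\mathcal J$.

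By (H4), $y$ leads into $U$. So the return times of $y$ contain an interval. Being closed under addition, they contain all large times. By (H4) and compactness, every point of $K=\{V\le8k_0\}$ leads into $U$ within a bounded time. We can therefore fix $T>1$ with $e^{-c_0T}\le\frac12$ such that every point of $K$ leads to $y$ in time exactly $T-1$.

*Step 2: local contraction.* Let $0\le\varphi\le1$ be Lipschitz, and put $u=T_t\varphi$. By (a), there is a neighbourhood $W$ of $(1,y)$, independent of $\varphi$, on which $\operatorname{osc}u\le\frac12$. So either $u\ge\frac14$ on $W$, or $1-u\ge\frac14$ on $W$. Both $u$ and $1-u$ are nonnegative supersolutions.

Finitely many controls suffice to steer $\{T\}\times K$ into $W$. Thus Lemma 10 applies in a bounded subset of $(0,\infty)\times\mathbb R^d$. It gives $\eta>0$ such that
$$\operatorname{osc}_KT_T\varphi\le(1-\eta)\operatorname{osc}\varphi.\tag{6.1}$$
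The approximations in (a) extend (6.1) to bounded Borel data.

*Step 3: the Harris argument,* following [HM, ZZ]. Itô's formula and (H3) give $T_tV\le e^{-c_0t}V+k_0$. Put $\beta=\eta/(2k_0)$ and
$$[\varphi]=\sup_{x,x'}\frac{|\varphi(x)-\varphi(x')|}{2+\beta V(x)+\beta V(x')}.$$
If $[\varphi]\le1$, subtracting a constant gives $|\varphi|\le1+\beta V$. Truncate to write $\varphi=\varphi_1+\varphi_2$, with $|\varphi_1|\le1$ and $|\varphi_2|\le\beta V$. With $v=V(x)+V(x')$,
$$|T_T\varphi(x)-T_T\varphi(x')|\le|T_T\varphi_1(x)-T_T\varphi_1(x')|+\beta(v/2+2k_0).$$
If $v\le8k_0$, the right side is at most $2-\eta+\beta v/2$, by (6.1). If $v>8k_0$, it is at most $2+\frac34\beta v$. Thus $T_T$ is a strict contraction for $[\cdot]$. The Lyapunov bound also gives $[T_t\varphi]\le C[\varphi]$ for all $t$. Hence $[T_t\varphi]\le Ce^{-\rho t}[\varphi]$.

For all $t'\ge0$,
$$|T_{t+t'}\varphi(x)-T_t\varphi(x)|\le[T_t\varphi]\big(2+\beta V(x)+\beta T_{t'}V(x)\big)\le Ce^{-\rho t}(1+V(x))[\varphi].$$
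So $T_t\varphi$ converges at the stated rate to a constant $\widetilde{\mathbb E}[\varphi]$. The limit is a sublinear expectation and is invariant. It satisfies $\widetilde{\mathbb E}[1_{\{V>R\}}]\le k_0/R$.

If $\mathcal E$ is another invariant sublinear expectation as in the statement, then
$$|\mathcal E[\varphi]-\widetilde{\mathbb E}[\varphi]|\le\mathcal E\big[|T_t\varphi-\widetilde{\mathbb E}[\varphi]|\big]\le\|\varphi\|_\infty\Big(Ce^{-\rho t}(1+R)+2\,\mathcal E[1_{\{V>R\}}]\Big).$$
Let $t\to\infty$ and then $R\to\infty$. ∎
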